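# Matroid Parity with Several Budgets

Claude

*Autonomous unpublished manuscript*

## Abstract

Grandoni and Zenklusen studied weight maximization over an independence system under a constant number $k$ of strict budget constraints. They gave deterministic polynomial-time approximation schemes (PTASs) for a single matroid and, when $k=2$, for matchings. Later work handled matchings for every constant $k$, and matroid intersection by a randomized scheme.

We give a deterministic PTAS, for every constant $k$, for $k$-budgeted *matroid parity* in an arbitrary matroid given by an independence oracle. This problem contains all the preceding ones. To our knowledge, no approximation scheme was known for it even without budgets, and no deterministic scheme was known for matroid intersection with two budgets. The proof has three parts:

1. Adjacent vertices of the matroid parity polytope differ in cardinality by at most one.

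2. In every independence system with this adjacency property, a solution that cannot be improved by changing at most $s$ elements is within a factor $1-O(1/\sqrt s)$ of the maximum weight. The key is a new patching lemma.

3. Local search on an exponential potential then meets all budgets up to an additive error, which a guessing step removes.

## 1 Introduction

Let $E$ be a set of $m\ge2$ elements. Let $\mathcal F\subseteq 2^E$ be an *independence system*, that is, a nonempty family closed under taking subsets. We access $\mathcal F$ through a membership oracle. The input also contains weights $w:E\to\mathbb Q_+$, lengths $\ell_1,\dots,\ell_k:E\to\mathbb Q_+$ and budgets $L_1,\dots,L_k\in\mathbb Q_+$. Functions on $E$ are extended to subsets by summation. The *$k$-budgeted problem* on $\mathcal F$ is

$$\text{maximize } w(S)\quad\text{subject to } S\in\mathcal F,\ \ \ell_i(S)\le L_i\ \ (1\le i\le k).$$

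We write $OPT$ for an optimal solution. The main examples are the following.

- $k$-BUDGETED MATCHING: the members of $\mathcal F$ are the matchings of a graph.
- $k$-BUDGETED MATROID INTERSECTION: they are the common independent sets of two matroids.
- $k$-BUDGETED MATROID PARITY: $E$ is a partition of the ground set of a matroid into pairs, and $S\subseteq E$ belongs to $\mathcal F$ if the union of its pairs is independent.

The third problem, also called matroid matching, contains the other two. For matchings, pair the two ends of each edge and use the partition matroid that allows one end per node. For intersection, take the direct sum of the two matroids and pair the two copies of each element.

Matroid parity is also harder than these special cases. Solving it exactly takes exponentially many oracle calls, even with unit weights and no budgets [13, 18]. The schemes of [1, 4, 9, 10] that start from an optimal solution of a linear or Lagrangian relaxation therefore do not carry over.

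### 1.1 Our Results

Throughout, $\varepsilon\in(0,1]$, and running times omit a factor polynomial in the input size. Our main result is the following.

**Theorem 1.** *For every constant $k\ge0$, $k$-BUDGETED MATROID PARITY has a deterministic PTAS in the independence oracle model.*

This contains the PTASs of Grandoni and Zenklusen for one matroid and for 2-budgeted matching [10, Corollary 5 and Theorem 6]. Those authors suggested matroid intersection as the next target for their deterministic approach. The scheme later found for that problem by Chekuri, Vondrák and Zenklusen [4] is randomized.

**Corollary 2.** *For every constant $k$, $k$-BUDGETED MATROID INTERSECTION has a deterministic PTAS for arbitrary matroids.*

Our proof uses just one property of matroid parity. Call two members of a set family *adjacent* if their incidence vectors are the ends of an edge of the convex hull of all its incidence vectors.

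**Definition 3.** *An independence system is **gradual** if $\big||A|-|B|\big|\le1$ for any two adjacent members $A$ and $B$.*

**Theorem 4.** *The solutions of any matroid parity instance form a gradual independence system.*

The proof is in Section 2. Adjacent members of a gradual system may still be far apart, as the two perfect matchings of a long even cycle are. Nevertheless, we show in Section 3 that short moves are enough for approximate optimization.

**Theorem 5. (Local optima)** *Let $\mathcal F$ be gradual, $w:E\to\mathbb R_+$ and $s\ge1$. Suppose that $A\in\mathcal F$ satisfies $w(A')\le w(A)$ for all $A'\in\mathcal F$ with $|A\Delta A'|\le s$. Then*
$$w(A)\ge\Big(1-\frac{1800}{\sqrt s}\Big)\,w(B)\qquad\text{for all }B\in\mathcal F.$$

The idea is to patch two solutions at distance $n$ into a third one that is far from both. Its weight falls short of the interpolated weight by only $O(\sqrt n)$ times the average weight of an element. An improving move can thus be shortened by a constant factor at a relative cost of $O(1/\sqrt n)$, and these costs form a geometric series. We have not tried to optimize the constant.

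In Section 4 we apply Theorem 5 to the linearization of a potential that penalizes both missing weight and excess length. This gives the next theorem, which together with Theorem 4 proves Theorem 1.

**Theorem 6.** *On every gradual independence system, a feasible solution of the $k$-budgeted problem of weight at least $(1-\varepsilon)w(OPT)$ can be computed deterministically in time $m^{O((k+1)\log(k+2)/\varepsilon^4)}$.*

Theorem 6 also covers stable sets in claw-free graphs. Indeed, the symmetric difference of two adjacent stable sets induces a connected bipartite graph [5], which in the claw-free case is a path or an even cycle.

Without budgets, a more direct algorithm attains the optimal order of the exponent (see Section 5).

**Theorem 7.** *On every gradual independence system, a $(1-\varepsilon)$-approximate maximum weight member can be computed deterministically in time $m^{O(1/\varepsilon)}$.*

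### 1.2 Related Work

For one budget, Berger, Bonifaci, Grandoni and Schäfer [1] gave PTASs for matching and matroid intersection by patching two adjacent Lagrangian optima. Doron-Arad, Kulik and Shachnai [6] improved these to efficient PTASs, in which the degree of the polynomial does not depend on $\varepsilon$. See [7] for recent developments. With two budgets, an efficient PTAS would imply $\mathrm{W}[1]=\mathrm{FPT}$, already for $\mathcal F=2^E$ [15].

After [10], deterministic PTASs for $k$-BUDGETED MATCHING were given by Chekuri, Vondrák and Zenklusen [4] and by Grandoni, Ravi, Singh and Zenklusen [9]. We claim no speed-up in the cases where a deterministic scheme was already known. For matroid parity with a given linear representation, a randomized scheme follows by combining the algebraic algorithm of [3] with [19] and the feasibilization theorem of [10].

Without budgets, weighted parity in represented matroids can be solved exactly [12]. For general matroids, Lee, Sviridenko and Vondrák [17] proved that local search is a PTAS for *unit* weights. Soto [20] allowed arbitrary weights, but only in strongly base orderable matroids. For matroid intersection, near-optimality of weighted local optima was proved in [16]. These three results are the closest predecessors of Theorem 5. To our knowledge, the weighted problem in general matroids had remained open, so Theorem 1 is new even for $k=0$. A recent account of matroid parity algorithms appears in [11].

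Several of our tools have earlier sources. Theorem 4, and the plan of imposing the pairs one at a time, were suggested by the closure theorems of Kobayashi, Murota and Tanaka [14] for M-convex functions on jump systems. The theorem can also be derived from their results; we give a short direct proof. Exponential potentials are standard in packing and covering (see, e.g., [21]). Guessing large elements and then discarding a few to restore feasibility is a variant of feasibilization [10]. The small bonus given to the current solution in Section 5 resembles the relaxed optimality conditions of scaling algorithms [8].

## 2 A Property of the Matroid Parity Polytope

Two distinct members $X,Y$ of a set family are adjacent if and only if some linear function is maximized over the family exactly at $X$ and $Y$. The *interval* $[X,Y]$ consists of the members $Z$ of the family with $X\cap Y\subseteq Z\subseteq X\cup Y$. It is the vertex set of a face of the convex hull. Hence two members of an interval are adjacent in the family if and only if they are adjacent in the interval. We write $\chi_X$ for the incidence vector of $X$.

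*Proof of Theorem 4.* Let $(V,\mathcal I)$ be the matroid and $E$ the partition of $V$ into pairs. For $G\subseteq E$, let $\mathcal I_G$ consist of the independent sets that contain both or neither of the elements of each pair in $G$. Let $V_G$ be the set of elements not covered by $G$, and define
$$d_G(X,Y)=|(X\Delta Y)\cap V_G|+\big||X|-|Y|\big|.$$
This function satisfies the triangle inequality. It is even on $\mathcal I_G$, because $|X\Delta Y|$ and $|X|-|Y|$ have the same parity and $(X\Delta Y)\setminus V_G$ is a union of pairs. We prove by induction on $|G|$ that
$$d_G(X,Y)\le2\quad\text{whenever $X$ and $Y$ are adjacent in }\mathcal I_G.\tag{1}$$
For $G=E$ this is the theorem.

Let $G=\emptyset$, and let $X,Y$ be adjacent with $|X|\le|Y|$. If $|X|<|Y|$, there is $y\in Y\setminus X$ such that $X'=X+y$ and $Y'=Y-y$ are independent. If $|X|=|Y|$, apply symmetric basis exchange [2] to the truncation of the matroid to rank $|X|$. It gives $x\in X\setminus Y$ and $y\in Y\setminus X$ such that $X'=X-x+y$ and $Y'=Y+x-y$ are independent. In both cases $\chi_{X'}+\chi_{Y'}=\chi_X+\chi_Y$ and $X'\ne X$. Adjacency forces $X'=Y$, so $d_\emptyset(X,Y)=2$.

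Now assume (1) for $G$, and let $G'$ be obtained by adding a pair $\{a,b\}$. Suppose that $X,Y$ are adjacent in $\mathcal I_{G'}$ and $d_{G'}(X,Y)\ge4$. Let $\mathcal J$ be the interval $[X,Y]$ in $\mathcal I_G$. Call a member of $\mathcal J$ *split* if it contains exactly one of $a,b$. The unsplit members form the interval $[X,Y]$ in $\mathcal I_{G'}$.

If no member is split, then $X,Y$ are adjacent in $\mathcal I_G$. This contradicts (1), since $d_G\ge d_{G'}$. So some member is split. This forces $a,b\in X\Delta Y$, and hence $d_G(X,Y)\ge6$.

Choose a linear function $c$ that is maximized over the unsplit members exactly at $X$ and $Y$. We may assume that $c$ takes distinct values on the split members. To see this, note that the $a$- and $b$-coordinates of the difference of two split incidence vectors sum to $0$, whereas those of $\chi_X-\chi_Y$ sum to $\pm2$. These vectors are thus not parallel, and a small generic perturbation preserving $c(X)=c(Y)$ breaks all ties among split members.

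Let $Z$ be the split member maximizing $c$. By the triangle inequality and parity, one of $d_G(X,Z)$ and $d_G(Y,Z)$ is at least $4$. By symmetry, assume that $d_G(X,Z)\ge4$, and that $Z$ differs from $X$ on $a$ and agrees with it on $b$.

Consider the interval $[X,Z]\subseteq\mathcal J$ in $\mathcal I_G$. All its members agree with $X$ on $b$. Those that also agree with $X$ on $a$ are unsplit and different from $Y$, so $X$ is the unique maximizer of $c$ among them. The others are split, so $Z$ is the unique maximizer among them. Change the coefficient $c(a)$ so that $X$ and $Z$ have equal value. They are then the only maximizers over $[X,Z]$. Thus they are adjacent in $\mathcal I_G$, contradicting (1). $\square$

## 3 Local Optima in Gradual Systems

From now on $\mathcal F$ is a gradual independence system, and intervals are taken in $\mathcal F$. The *distance* between two sets is the size of their symmetric difference. In this section we use Definition 3 only through the following lemma.

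**Lemma 8.** *Let $C,D\in\mathcal F$ and $\alpha\in[0,1]$ be such that $j=\alpha|C|+(1-\alpha)|D|$ is an integer. For every affine function $f$ of the incidence vector, there is $Z\in[C,D]$ with $|Z|=j$ and $f(Z)\ge\alpha f(C)+(1-\alpha)f(D)$.*

*Proof.* Let $Q$ be the face spanned by $[C,D]$, and let $H$ be the hyperplane $\sum_e x_e=j$. No edge of $Q$ has its ends strictly on opposite sides of $H$, since their cardinalities would differ by at least two. Hence every vertex of $Q\cap H$ is a vertex of $Q$. The polytope $Q\cap H$ contains $\alpha\chi_C+(1-\alpha)\chi_D$, so a vertex of it maximizing $f$ is as required. $\square$

### 3.1 The Patching Lemma

**Lemma 9.** *Let $w:E\to\mathbb R_+$, and let $A,B\in\mathcal F$ have distance $n\ge100$. There is $S\in[A,B]$ such that $t=|A\Delta S|$ satisfies $n/8\le t\le7n/8$ and*
$$w(S)\ge\Big(1-\frac tn\Big)w(A)+\frac tn\,w(B)-\frac{7\,w(A\Delta B)}{\sqrt n}.$$

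Here is the intuition. Two solutions start at $A$ and $B$ and move towards each other in turns. Suppose that the resting one cannot lower its cardinality at a certain price. Whenever the moving one falls two below it in cardinality, Lemma 8 then lets the moving one regain an element and recover about that price. It keeps advancing until it cannot lower its own cardinality even at a slightly higher price, and then the roles are swapped. The price cannot rise for long, because deleting a light element is always possible. So one of the two solutions must reach the middle.

*Proof.* Put $\mu=w(A\Delta B)/n$ and $\eta=\mu/\sqrt n$. Call $e\in A\Delta B$ *light* if $w(e)\le2\mu$. At least $n/2$ elements are light. The statement is symmetric in $A$ and $B$, so we may assume that at least $n/4$ light elements lie in $A\setminus B$.

For $S\in[A,B]$ write $t(S)=|A\Delta S|$. Call $S$ *left* if $t(S)<n/8$, *right* if $t(S)>7n/8$, and *central* otherwise. Left and right are the two *sides*. With $t=t(S)$, define
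$$v(S)=w(S)-\Big(1-\frac tn\Big)w(A)-\frac tn\,w(B)+\frac{3\eta}{n}\,t(n-t).$$
Then $v(A)=v(B)=0$. The last term is at most $3\eta n/4$, and $\eta n=w(A\Delta B)/\sqrt n$. It therefore suffices to find a central $S$ with $v(S)\ge-6\eta n$. Assume for a contradiction that
$$v(S)<-6\eta n\quad\text{for every central }S.\tag{2}$$

**Wide pairs.** A left set $C$ and a right set $D$ with $A\Delta C\subseteq A\Delta D$ form a *wide pair*. We regard the pair as unordered. Its members have distance greater than $3n/4$. If $\{C,D\}$ is wide and $Z\in[C,D]$ is on the side of $C$, then $\{Z,D\}$ is wide and $[Z,D]\subseteq[C,D]$. Moreover, $Z$ is strictly closer to $D$ than $C$ is, unless $Z=C$.

Let $\{C,D\}$ be wide, and let $j=\alpha|C|+(1-\alpha)|D|$ be an integer strictly between $|C|$ and $|D|$. We claim that there is $Z\in[C,D]$ with
$$|Z|=j\qquad\text{and}\qquad v(Z)\ge\alpha v(C)+(1-\alpha)v(D)+\tfrac32\eta.\tag{3}$$
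Indeed, $t(\cdot)$ is affine in the incidence vector, and so is
$$f(S)=v(S)-\frac{3\eta}{n}\big(t(S)-t(C)\big)\big(t(D)-t(S)\big),$$
because the quadratic terms cancel. Also, $f$ agrees with $v$ at $C$ and $D$. Let $Z$ be given by Lemma 8. It differs from $C$ and $D$, so $t(Z)$ is an integer strictly between $t(C)$ and $t(D)$. Therefore $v(Z)-f(Z)\ge\frac{3\eta}{n}(|C\Delta D|-1)\ge\frac32\eta$, which proves (3).

**The sequence of pairs.** For an affine function $h:\mathbb R\to\mathbb R$, call $S$ *$h$-good* if $v(S)\ge h(|S|)$. Let $I=\lceil3\sqrt n\rceil+1$. For $i=0,\dots,I$ we construct a wide pair $\{C_i,D_i\}$ and an affine function $h_i$ of slope $i\eta$. The side of $D_i$ will alternate with $i$, and the following will hold.

(a) The sets $C_i$ and $D_i$ are $h_i$-good, and their cardinalities differ by at most one.

(b) No $h_i$-good set in $[C_i,D_i]$ of cardinality $|D_i|-1$ is on the side of $D_i$.

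(c) $h_i(|D_i|)\ge-\eta\,i(i+3)/2$.

Since $i\le3\sqrt n+2$ and $n\ge100$, property (c) gives
$$h_i(|D_i|-1)\ge-\eta\,\frac{i(i+5)}2\ge-\eta\,\frac{9n+27\sqrt n+14}{2}\ge-6\eta n.$$
So, by (2), properties (b) and (c) imply a fourth one.

(d) Every $h_i$-good set in $[C_i,D_i]$ of cardinality $|D_i|-1$ is on the side of $C_i$.

To start, let $h_0=0$. Choose a wide pair $\{C_0,D_0\}$ of $h_0$-good sets at minimum distance; $\{A,B\}$ is one candidate. No other set in $[C_0,D_0]$ is $h_0$-good. Such a set would be non-central by (2), and would give a closer wide pair. This proves (b), and together with (3) it proves (a). Property (c) is trivial.

Suppose that stage $i<I$ has been constructed. Put $r=|D_i|$ and
$$h_{i+1}(j)=h_i(j)-\eta\,(r+1-j).$$
This function has slope $(i+1)\eta$, and $h_{i+1}(j)\le h_i(j)$ for $j\le r+1$. Let $\mathcal X$ be the family of $h_{i+1}$-good sets in $[C_i,D_i]$ that are on the side of $C_i$ and have cardinality in $\{r-2,\dots,r+1\}$. By (a), $C_i\in\mathcal X$. Choose $X\in\mathcal X$ closest to $D_i$.

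Suppose that $|X|=r-2$. Applying (3) to the wide pair $\{X,D_i\}$ gives $Z\in[X,D_i]$ with $|Z|=r-1$ and
$$v(Z)\ge\frac{\big(h_i(r-2)-3\eta\big)+h_i(r)}2+\frac32\eta=h_i(r-1).$$
By (d), $Z$ is on the side of $C_i$. Thus $Z\in\mathcal X$, and $Z$ is closer to $D_i$ than $X$ is. This is a contradiction, so $r-1\le|X|\le r+1$.

Set $C_{i+1}=D_i$ and $D_{i+1}=X$. Property (a) holds. A set violating (b) would belong to $\mathcal X$ and be closer to $D_i$ than $X$ is, so (b) holds too. Finally,
$$h_{i+1}(|X|)\ge h_{i+1}(r-1)=h_i(r)-(i+2)\eta\ge-\eta\,\frac{(i+1)(i+4)}2,$$
which is (c). This completes the construction.

**The contradiction.** Since the sides alternate, $D_i$ is left for some $i\in\{I-1,I\}$. For this $i$, the slope of $h_i$ is $i\eta\ge3\mu$. The set $C_i\Delta D_i$ omits fewer than $n/4$ elements of $A\Delta B$, so it contains a light element $e\in A\setminus B$. As $A\Delta D_i\subseteq A\Delta C_i$, we have $e\in D_i\setminus C_i$.

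Let $Z=D_i-e$. Since $\mathcal F$ is an independence system, $Z\in[C_i,D_i]$. Moreover $t(Z)=t(D_i)+1$, and
$$v(Z)-v(D_i)=-w(e)-\frac{w(B)-w(A)}n+\frac{3\eta}n\big(n-2t(D_i)-1\big)\ge-2\mu-\mu\ge-i\eta.$$
Hence $Z$ is $h_i$-good, and by (d) it is right. But $t(Z)<n/8+1\le7n/8$, a contradiction. $\square$

### 3.2 From Patching to Local Optima

*Proof of Theorem 5.* We may assume $\sqrt s>1800$, as otherwise there is nothing to prove. Define
$$n_j=(8/7)^js,\qquad\rho_0=1,\qquad\rho_{j+1}=\rho_j-112/\sqrt{n_j}.$$
Since $1-\sqrt{7/8}\ge1/16$, we have $\rho_j\ge1-1792/\sqrt s>0$ for all $j$. We show by induction on $j$ that
$$w(A\setminus B)\ge\rho_j\,w(B\setminus A)\quad\text{for all }B\in\mathcal F\text{ with }|A\Delta B|\le n_j.\tag{4}$$
Taking $j$ large and adding $w(A\cap B)$ to both sides then proves the theorem.

For $j=0$, (4) is the hypothesis on $A$. Assume (4) for $j$. It is enough to consider $B$ at distance $n$ from $A$ with $n_j<n\le n_{j+1}$. Let $w'$ equal $w$ on $A$ and $\rho_jw$ outside $A$, and put
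$$\Gamma=w'(B)-w'(A)=\rho_j\,w(B\setminus A)-w(A\setminus B).$$
If $\Gamma\le0$ we are done. Otherwise $w'(A\Delta B)\le2w(B\setminus A)$. Apply Lemma 9 to $w'$, obtaining a set $S$. Since $|A\Delta S|\le7n/8\le n_j$, the induction hypothesis gives $w'(S)\le w'(A)$. Therefore
$$0\ge w'(S)-w'(A)\ge\frac\Gamma8-\frac{14\,w(B\setminus A)}{\sqrt n}.$$
It follows that $\Gamma\le112\,w(B\setminus A)/\sqrt{n_j}$, which is (4) for $j+1$. $\square$

## 4 A PTAS for $k$ Budgets

Fix the parameters
$$q=\lceil4/\varepsilon\rceil,\qquad\delta=1/q,\qquad s=(1800\,q)^2,\qquad\theta=\delta/s,\qquad T=4\lceil\ln(k+2)\rceil/\theta.$$
Then $T$ is an integer of order $\log(k+2)/\varepsilon^3$. A *neighbor* of $S\in\mathcal F$ is a member of $\mathcal F$ at distance at most $s$ from $S$. For this value of $s$, the factor in Theorem 5 is $1-\delta$.

### 4.1 The Local Search Procedure

In this subsection we are given rational functions $a_0,\dots,a_k:E\to[0,1]$ and rational targets $b_0,\dots,b_k\in[0,m]$. We assume that some unknown $B\in\mathcal F$ satisfies
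$$a_0(B)\ge b_0\qquad\text{and}\qquad a_i(B)\le b_i\quad(1\le i\le k).\tag{5}$$
Let $\lambda=(1-\delta)/(1+\delta)$, so that $\lambda^2\ge1-4\delta$. Define the *violations* and the *potential* of $S\in\mathcal F$ by
$$y_0(S)=\lambda^2b_0-a_0(S),\qquad y_i(S)=a_i(S)-b_i\quad(1\le i\le k),\qquad\Phi(S)=\sum_{i=0}^k\exp\big(\theta y_i(S)\big).$$
Put $\xi=\theta/(2m(k+1))$.

**Lemma 10.** *If some violation of $S\in\mathcal F$ exceeds $T$, then $S$ has a neighbor $S'$ with $\Phi(S')\le(1-\xi)\Phi(S)$.*

*Proof.* Write $y_i=y_i(S)$, $y=\max_iy_i>T$ and $\Phi_i=\exp(\theta y_i)$. Let $\sigma_0=1$ and $\sigma_i=-1$ for $i\ge1$. Define
$$g(e)=\begin{cases}\sum_{i=0}^k(\sigma_i+\delta)\,\Phi_i\,a_i(e)&\text{if }e\in S,\\[2pt]\sum_{i=0}^k(\sigma_i-\delta)\,\Phi_i\,a_i(e)&\text{if }e\notin S.\end{cases}$$

Consider a neighbor $S'$, and put $X=S'\setminus S$ and $Y=S\setminus S'$. Passing to $S'$ changes the $i$th exponent by $z_i=-\theta\sigma_i(a_i(X)-a_i(Y))$. We have $|z_i|\le\theta\,a_i(X\cup Y)\le\theta s=\delta$. Hence
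$$\exp(z_i)-1\le z_i+z_i^2\le z_i+\delta\theta\,a_i(X\cup Y)=-\theta\big((\sigma_i-\delta)a_i(X)-(\sigma_i+\delta)a_i(Y)\big).$$
Multiplying by $\Phi_i$ and summing gives
$$\Phi(S')-\Phi(S)\le-\theta\big(g(S')-g(S)\big).$$
Let $\zeta=\exp(\theta y)/(2m)$. Since $\theta\zeta\ge\xi\Phi(S)$, it suffices to find a neighbor with $g(S')-g(S)>\zeta$. Suppose that there is none.

Removing one element gives a neighbor, so $g(e)\ge-\zeta$ for $e\in S$. Define nonnegative weights by
$$\hat g(e)=g(e)+\zeta\quad(e\in S),\qquad\hat g(e)=\max\{g(e)-\zeta,0\}\quad(e\notin S).$$
We claim that no neighbor $S'$ has $\hat g(S')>\hat g(S)$. If one did, we could drop from it the elements of $S'\setminus S$ with $\hat g(e)=0$. The resulting neighbor $S''\ne S$ would satisfy
$$g(S'')-g(S)=\hat g(S'')-\hat g(S)+\zeta\,|S\Delta S''|>\zeta.$$

Theorem 5 therefore gives $\hat g(S)\ge(1-\delta)\hat g(B)\ge\lambda\hat g(B)$. Since $\hat g(S)\le g(S)+\zeta m$ and $\hat g(B)\ge g(B)-\zeta m$, we obtain
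$$\lambda g(B)-g(S)\le2\zeta m=\exp(\theta y).\tag{6}$$

On the other hand, $g(B)\ge\sum_i(\sigma_i-\delta)\Phi_ia_i(B)$. Using (5) and the definition of $\lambda$, we get
$$\lambda g(B)-g(S)\ge\sum_{i=0}^k\Phi_i\big(\lambda(\sigma_i-\delta)a_i(B)-(\sigma_i+\delta)a_i(S)\big)\ge(1+\delta)\,\Phi_0y_0+(1-\delta)\sum_{i=1}^k\Phi_iy_i.$$
On the right, a term with $y_i=y$ is at least $(y/2)\exp(\theta y)$. Each of the other $k$ terms is at least $-1/\theta$, because $x\exp(\theta x)\ge-1/(2\theta)$ for all real $x$. With (6), this yields
$$(y/2-1)\exp(\theta y)\le k/\theta.$$
But $y>T$ implies both $y/2-1\ge1/\theta$ and $\exp(\theta y)>k$, a contradiction. $\square$

**Lemma 11.** *Under assumption (5), one can compute deterministically, in time $m^{O(s)}$, a set $S\in\mathcal F$ with*
$$a_0(S)\ge(1-4\delta)b_0-T\qquad\text{and}\qquad a_i(S)\le b_i+T\quad(1\le i\le k).$$

*Proof.* Start with $S=\emptyset$. While some violation exceeds $T$, evaluate $\Phi$ on all neighbors of $S$ with relative error at most $\xi/8$, and move to the neighbor with the smallest computed value. All exponents have absolute value at most $m$, so each evaluation takes polynomial time.

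By Lemma 10, each move multiplies the potential by at most
$$(1-\xi)\,\frac{1+\xi/8}{1-\xi/8}\le1-\xi/2.$$
Initially $\Phi\le(k+1)\exp(m)$, and $\Phi\ge1$ as long as the loop continues. The number of moves is thus $O((m+\ln(k+1))/\xi)$. At termination all violations are at most $T$, which gives the claim. $\square$

If the procedure is run on an input violating (5), we abort it once it exceeds this bound on the number of moves.

### 4.2 The Algorithm

*Proof of Theorem 6.* Put $N=qT$ and $\ell_0=w$. We first try all sets of at most $(k+1)N$ elements, so we may assume that $OPT$ is larger.

For $i=0,1,\dots,k$ in turn, let $H_i$ consist of $N$ elements of $OPT\setminus(H_0\cup\dots\cup H_{i-1})$ with the largest values of $\ell_i$. We guess these sets by enumeration. Put $H=\bigcup_iH_i$ and $p_i=\min_{e\in H_i}\ell_i(e)$, and define
$$E'=\{e\in E\setminus H:\ \ell_i(e)\le p_i\text{ for }0\le i\le k\},\qquad\mathcal F'=\{S\subseteq E':\ S\cup H\in\mathcal F\}.$$
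The polytope of $\mathcal F'$ is a translate of a face of the polytope of $\mathcal F$. Thus $\mathcal F'$ is a gradual independence system. It contains $B=OPT\setminus H$.

If $p_i>0$, let $a_i=\ell_i/p_i$ on $E'$ and $a_i=0$ elsewhere, and for $i\ge1$ let
$$b_i=\min\{m,\ (L_i-\ell_i(H))/p_i\}.$$
If $p_i=0$, then $\ell_i$ vanishes on $E'$, and we put $a_i=0$ and $b_i=0$. We also guess $b_0=\lfloor a_0(B)\rfloor\in\{0,\dots,m\}$. Now (5) holds, and Lemma 11 gives $S\in\mathcal F'$ with
$$w(S)\ge(1-4\delta)w(B)-(T+1)p_0,\qquad\ell_i(S)\le L_i-\ell_i(H)+Tp_i\quad(1\le i\le k).$$

For $1\le i\le k$, let $R_i$ consist of $T$ elements of $H_i$ of smallest weight. The candidate solution for this guess is
$$S^*=(S\cup H)\setminus(R_1\cup\dots\cup R_k)\in\mathcal F.$$
It satisfies every budget, because $\ell_i(R_i)\ge Tp_i$. Since $T=\delta N$, we have $w(R_i)\le\delta\,w(H_i)$ and $(T+1)p_0\le2\delta\,w(H_0)$. The sets $H_i$ are disjoint, so
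$$w(S^*)\ge(1-4\delta)w(B)+(1-2\delta)w(H)\ge(1-\varepsilon)w(OPT).$$

The algorithm discards guesses for which $H$ is infeasible, and returns the heaviest feasible candidate it finds. There are $m^{O((k+1)N)}$ guesses, each handled in time $m^{O(s)}$. As $s\le N=O(\log(k+2)/\varepsilon^4)$, the running time is as stated. $\square$

## 5 A Faster PTAS without Budgets

*Proof of Theorem 7.* Let $q=\lceil1/\varepsilon\rceil$ and $W=\max_ew(e)$. We maintain a set $A\in\mathcal F$ and auxiliary weights $u$, while a clock $\tau$ runs from $0$ to $W$. Initially $A=\emptyset$ and $u(e)=w(e)-W$ for all $e$. The weight $u(e)$ grows at rate $1+1/q$ while $e\in A$, and at rate $1$ otherwise. For any $A'\in\mathcal F$, the difference $u(A')-u(A)$ therefore changes at rate
$$|A'|-|A|-|A\setminus A'|/q.\tag{7}$$
Call $A'\in\mathcal F$ a *candidate* if $|A'|=|A|+1$ and $|A\setminus A'|<q$. As soon as a candidate satisfies $u(A')=u(A)$, we replace $A$ by it. When $\tau=W$, we return $A$.

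We claim that $A$ always maximizes $u$ over $\mathcal F$. This holds initially and is preserved by replacements. Suppose that $A$ is a maximizer at some moment when no candidate ties with it, but is not a maximizer immediately afterwards. Then the face of maximizers contains a set for which (7) is positive. The expression (7) is affine in $\chi_{A'}$ and vanishes at $A$. So it is also positive at some vertex $A'$ of this face that is adjacent to $A$. Since $\mathcal F$ is gradual, $|A'|-|A|\le1$. Positivity of (7) then forces $A'$ to be a candidate, a contradiction.

There are at most $m$ replacements, and the next one is found by examining $m^{O(q)}$ candidates. For each candidate, the rate (7) lies in $\{1/q,2/q,\dots,1\}$. A common denominator of $\tau$ and the weights thus grows by a factor of at most $q^2$ per replacement, and all numbers have polynomial size.

Since $A$ maximizes $u$ over an independence system, its elements have nonnegative $u$-weight. An element $e$ therefore cannot first enter $A$ before time $W-w(e)$, so it spends at most $w(e)$ time units in $A$. At the end we have $w\le u\le(1+1/q)w$, and consequently
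$$(1+1/q)\,w(A)\ge u(A)\ge u(OPT)\ge w(OPT).\qquad\square$$

The classical hard instances [13, 18] show that the exponent has the right order. Take $m$ pairs and a positive integer $\nu<1/\varepsilon$. Declare every set of at most $2\nu$ elements independent, except for the unions of $\nu$ pairs. This is a matroid, and it remains one if a single such union is made independent. That change raises the unit-weight optimum from $\nu-1$ to $\nu$, and $(1-\varepsilon)\nu>\nu-1$. On the first matroid, a deterministic $(1-\varepsilon)$-approximation algorithm must therefore query all $\binom m\nu$ unions.

## 6 Conclusions

One condition on the edges of the solution polytope yields deterministic approximation schemes for any constant number of budgets, even when the unbudgeted problem cannot be solved exactly.

Two quantitative questions remain. The first is whether the term $O(1/\sqrt s)$ in Theorem 5 can be replaced by $O(1/s)$. Matchings in a path show that nothing better is possible. The second is whether the exponent in Theorem 6 can be lowered to $O((k+1)/\varepsilon)$, as Theorem 7 does for $k=0$.
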